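\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}

\title{The sixth moment of Dirichlet $L$-functions with a square-root error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

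\begin{document}

\begin{abstract}
We study the sixth moment of the $L$-functions of even primitive Dirichlet characters, averaged over the moduli $q\asymp Q$ and over a short segment of the critical line. Conrey, Iwaniec and Soundararajan evaluated this moment with an error $O(Q^{19/10+\epsilon})$, whereas the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith predicts an error $O(Q^{3/2+\epsilon})$. We prove the predicted error term unconditionally, uniformly for small shifts.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Moments are among the most studied statistics of a family of $L$-functions. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} have given conjectures for all integral moments, which include the lower order terms and the size of the error. For the even primitive characters modulo $q$, their conjecture (see \cite[Conjecture 2]{CIS}) says that the shifted $2k$-th moment equals an explicit main term of size about $q$, up to an error which is smaller by a factor $q^{-1/2+\epsilon}$. After summing over $q\asymp Q$, the predicted error is $O(Q^{3/2+\epsilon})$.

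For the sixth moment, Huxley \cite{Hux} obtained an upper bound of the right order on average over $q$. Conrey, Iwaniec and Soundararajan \cite{CIS} added a short average on the critical line and found the full main term, with an error $O(Q^{19/10+\epsilon})$. Chandee, Li, Matom\"aki and Radziwi{\l}{\l} \cite{CLMR6} removed the short average, with an error $O(Q^{2-11/1196+\epsilon})$. Recently Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} reached the error $O((TQ)^{7/4+\epsilon})$ in the parallel problem for twists of a cusp form on $\mathrm{PGL}(3)$, with an average over heights $t\asymp T$, where $Q^\epsilon\le T\le Q^{1/3-\epsilon}$. We will prove that the moment of \cite{CIS} has the conjectured error term $O(Q^{3/2+\epsilon})$.

As in \cite{CIS,ALS}, the main step is to replace a congruence $m\equiv\pm n \bmod q$ by a congruence modulo the complementary divisor, a device which Hooley \cite{Hoo} used for the variance of primes in progressions. What has prevented a square-root error is the restriction to primitive characters. It introduces a M\"obius variable, which in \cite{CIS} is split into two ranges, at the cost of a power of $Q$.

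We avoid this splitting by working with a Dirichlet series in the conductor. We multiply each of its terms by an Euler product depending on an auxiliary variable $s$. This product equals $1$ at $s=0$, respects the functional equation $s\mapsto -s$, and cancels the effect of primitivity to first order near $\re s=\frac12$, which is where we switch divisors. Cauchy's formula then brings us back to $s=0$. The use of functional equations and correction factors to continue such series comes from the theory of multiple Dirichlet series \cite{DGH}, and Baluyot and \v Cech \cite{BC} explained heuristically how its poles give the main terms in this family. The analogous loss in the cubic moment of quadratic characters was removed, by different arguments, by Young \cite{You} and by Diaconu and Whitehead \cite{DW}.

We begin with three concrete cases of our result. The notation is set up in Section \ref{s:def}, and the general theorem is stated in Section \ref{s:main}. The proofs occupy the last two sections, and some standard estimates are collected in an appendix.

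\section{Examples}\label{s:ex}

Throughout, $\Psi$ is a fixed smooth function supported in $[1,2]$, $Q\geq 2$, and $\sum^\flat$ denotes a sum over even primitive characters. For such a character $\chi \bmod q$ with $q>1$, the function
$$\Lambda(\tfrac12+s,\chi):=\Big(\frac q\pi\Big)^{s/2}\Gamma\Big(\frac14+\frac s2\Big)L(\tfrac12+s,\chi)$$
is entire and equals $\epsilon_\chi\Lambda(\frac12-s,\bar\chi)$, where $|\epsilon_\chi|=1$.

\subsection{Completed $L$-functions}
Our first example is the moment considered in \cite{CIS}.

\begin{theorem}\label{t:ex1}
There is a polynomial $P_\Psi$ of degree at most $9$ such that
$$\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_\R|\Lambda(\tfrac12+it,\chi)|^6\,dt=Q^2P_\Psi(\log Q)+O_\epsilon(Q^{3/2+\epsilon}).$$
\end{theorem}

\subsection{A Gaussian window}
The gamma factors can be replaced by other weights.

\begin{theorem}\label{t:ex2}
Fix $t_0\in\R$. There is a polynomial $P_{\Psi,t_0}$ of degree at most $9$ such that
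$$\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_\R|L(\tfrac12+it,\chi)|^6e^{-(t-t_0)^2}dt=Q^2P_{\Psi,t_0}(\log Q)+O_{\epsilon,t_0}(Q^{3/2+\epsilon}).$$
\end{theorem}

\subsection{Derivatives}
Let $\Xi_\chi(t):=\epsilon_\chi^{-1/2}\Lambda(\frac12+it,\chi)$, which is real for real $t$.

\begin{theorem}\label{t:ex3}
Fix integers $k_1,\dots,k_6\geq0$. There is a polynomial $P_{\Psi,\mathbf k}$ of degree at most $9+k_1+\dots+k_6$ such that
$$\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_\R\prod_{j=1}^6\Xi_\chi^{(k_j)}(t)\,dt=Q^2P_{\Psi,\mathbf k}(\log Q)+O_{\epsilon,\mathbf k}(Q^{3/2+\epsilon}).$$
\end{theorem}

\section{Definitions and Hypotheses}\label{s:def}

\subsection{Shifted moments}
For $\alpha=(\alpha_1,\dots,\alpha_6)\in\mathbb C^6$ we put
\begin{gather*}
\Lambda(\chi;\alpha):=\prod_{j=1}^3\Lambda(\tfrac12+\alpha_j,\chi)\Lambda(\tfrac12-\alpha_{j+3},\bar\chi)=\epsilon_\chi^{-3}\prod_{j=1}^6\Lambda(\tfrac12+\alpha_j,\chi),\\
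\delta(\alpha):=\frac12\sum_{j=1}^3(\alpha_j-\alpha_{j+3}),\qquad
G(\alpha):=\prod_{j=1}^3\Gamma\Big(\frac14+\frac{\alpha_j}2\Big)\Gamma\Big(\frac14-\frac{\alpha_{j+3}}2\Big).
\end{gather*}
In particular, $\Lambda(\chi;\alpha)$ is symmetric in the six shifts. We write $\alpha+it$ for the vector obtained by adding $it$ to every coordinate. If $I$ is one of the twenty three-element subsets of $\{1,\dots,6\}$, then $\alpha_I$ is the vector which lists the $\alpha_i$ with $i\in I$ first and the others afterwards.

The number of primitive characters modulo $q$ is $\phi^*(q)$, and $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$ of them are even. The symbol $\sum^*$ denotes a sum over primitive characters, and $\widetilde f(w):=\int_0^\infty f(x)x^{w-1}dx$.

\subsection{Hypotheses}
We need one assumption on the weight in the $t$-aspect.

\begin{hypothesis}\label{h:phi}
The function $\Phi(t)$ is holomorphic and bounded in the strip $|\im t|<1$.
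\end{hypothesis}

We fix $0<\eta\le10^{-3}$. Implied constants may depend on $\epsilon,\eta,\Phi$ and $\Psi$, and $C$ denotes an absolute constant which may change from line to line. Most of the proof is carried out for well separated shifts.

\begin{definition}\label{d:adm}
We call $\alpha$ admissible if $\sum_j|\alpha_j|\le\eta$ and $|\sum_j e_j\alpha_j|\ge\eta/2000$ for every non-zero $e\in\{-1,0,1\}^6$.
\end{definition}

Admissibility is preserved by permutations, and it implies that the twenty numbers $\delta(\alpha_I)$ are distinct. Every $\alpha$ with $|\alpha_j|=3^{j-7}\eta$ for $1\le j\le6$ is admissible.

\subsection{The formula for the average}
For $|\alpha_j|<\eta$, let $\B_p(\alpha)$ be the constant term of the Laurent expansion on $|Y|=1$ of
$$\prod_{j=1}^3\big(1-p^{-1/2-\alpha_j}Y\big)^{-1}\big(1-p^{-1/2+\alpha_{j+3}}Y^{-1}\big)^{-1},$$
and let
$$\Z(\alpha):=\prod_{i,j=1}^3\zeta(1+\alpha_i-\alpha_{j+3}),\qquad \Z_p(\alpha):=\prod_{i,j=1}^3\big(1-p^{-1-\alpha_i+\alpha_{j+3}}\big)^{-1}.$$
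Then $\B_p/\Z_p=1+O(p^{-3/2})$. The quantities $\B_p$, $\Z_p$, $\Z$ and $\delta$ are unchanged by $\alpha\mapsto\alpha+it$.

\begin{definition}
Following \cite{CFKRS,CIS}, we set $\widetilde\Q(q;\alpha):=\sum_I\Q(q;\alpha_I)$, where
$$\Q(q;\alpha):=\Big(\frac q\pi\Big)^{\delta(\alpha)}G(\alpha)\Z(\alpha)\prod_{p\nmid q}\frac{\B_p(\alpha)}{\Z_p(\alpha)}\prod_{p\mid q}\frac1{\Z_p(\alpha)}.$$
We also define
$$r(\alpha):=\frac{\Z(\alpha)}{2\pi^{\delta(\alpha)}}\int_\R\Phi(t)G(\alpha+it)\,dt\ \prod_p\frac{1-1/p}{\Z_p(\alpha)}\Big(\B_p(\alpha)+\sum_{f\ge1}\frac{\phi^*(p^f)}{p^{2f}}\Big).$$
\end{definition}

\begin{remark}\label{r:holo}
Suppose that $f$ is holomorphic for $|\alpha_j|<\eta$, and symmetric in the first three and in the last three variables. Then $\sum_If(\alpha_I)\Z(\alpha_I)$ is holomorphic as well. Indeed, its product with $\prod_{i<j}(\alpha_i-\alpha_j)$ is holomorphic and antisymmetric, hence divisible by each $\alpha_i-\alpha_j$. In particular $\widetilde\Q(q;\alpha+it)$ is holomorphic in $\alpha$.
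\end{remark}

\section{Main result}\label{s:main}

\begin{theorem}\label{t:main}
Assume that $\Phi$ satisfies Hypothesis \ref{h:phi}. For every $\epsilon>0$ there is an $\eta_0>0$ such that, uniformly for $|\alpha_1|,\dots,|\alpha_6|\le\eta_0$,
\begin{multline}\label{e:main}
\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_\R\Phi(t)\Lambda(\chi;\alpha+it)\,dt\\
=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\int_\R\Phi(t)\widetilde\Q(q;\alpha+it)\,dt+O(Q^{3/2+\epsilon}).
\end{multline}
\end{theorem}

\begin{remark}
Theorem 1 of \cite{CIS} is the case $\Phi=1$, $\alpha_j\ll1/\log Q$, with $19/10$ in place of $3/2$. Our proof does not use that theorem. Apart from classical facts, it needs only the eighth moment bound quoted in Lemma \ref{l:mean}.
\end{remark}

\begin{remark}
The averages over $q$ and over $t$ are both essential to the argument. We prove nothing for a single modulus or at the central point alone, and we do not know whether the exponent $3/2$ can be lowered.
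\end{remark}

\section{Proof of the main result}

\subsection{The Dirichlet series of the moment}
In this subsection $\alpha$ is admissible, $\delta:=\delta(\alpha)$, and all estimates are uniform in $\alpha$. For $\re w>6$ we define
$$Z(\alpha;w):=\sum_{q>1}q^{-w}\sumb_{\chi\bmod q}\int_\R\Phi(t)\Lambda(\chi;\alpha+it)\,dt.$$

\begin{proposition}\label{p:cont}
The function $Z(\alpha;w)$ continues meromorphically to $\re w>\frac32+8\eta$. It is holomorphic there except for at most simple poles at the points $w=2+\delta(\alpha_I)$, with residues $r(\alpha_I)$. It is $O((1+|w|)^C)$ when $\frac32+9\eta\le\re w\le\frac{13}2$ and $|w-2|\ge\frac1{10}$.
\end{proposition}

We will deduce this from five lemmas.

\subsubsection{A deformation of the series}
For $s,w\in\mathbb C$ and $1\le j\le3$, put
$$\sigma:=\re s,\qquad a_j:=\tfrac12+\alpha_j+s,\qquad b_j:=\tfrac12-\alpha_{j+3}+s,\qquad z:=w-\delta-3s.$$
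Let $\alpha^s:=(\alpha_1+s,\alpha_2+s,\alpha_3+s,\alpha_4-s,\alpha_5-s,\alpha_6-s)$ and $\alpha^*:=(\alpha_4,\alpha_5,\alpha_6,\alpha_1,\alpha_2,\alpha_3)$. Define the Laurent polynomials in $Y$
\begin{align*}
e_p(\alpha;s,w)&:=p^{-z}\sum_{j=1}^3\big(p^{-a_j}Y+p^{-b_j}Y^{-1}\big),\\
\theta_p(Y)&:=1-e_p(\alpha;s,w)-e_p(\alpha^*;-s,w)+e_p(\alpha;0,w)+e_p(\alpha^*;0,w),
\end{align*}
and the series
$$Z(\alpha;s,w):=\sum_{q>1}q^{-w}\sumb_{\chi\bmod q}\int_\R\Phi(t)\Lambda(\chi;\alpha^s+it)\prod_{p\nmid q}\theta_p\big(\chi(p)p^{-it}\big)\,dt.$$
Since $\theta_p=1$ at $s=0$, we have $Z(\alpha;0,w)=Z(\alpha;w)$. To remove the poles we use the entire functions
$$M_0(\alpha;s,w):=(z-2)(z-1)^2\zeta(z)^2\prod_{i,j=1}^3(a_i+b_j+z-3),\qquad M:=M_0(\alpha;s,w)M_0(\alpha^*;-s,w),$$
and we set $F(\alpha;s,w):=M\cdot Z(\alpha;s,w)$.

We call a function \emph{moderate} on a set if it is $O(e^{-2|\im s|}(1+|s|+|z|)^C)$ there. The real parts of $s$ and $z$ will always be bounded, so multiplication by $M$ preserves this property.

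\begin{lemma}\label{l:sym}
For $|\sigma|\le\frac65$ and $6<\re w<7$, the function $F$ is holomorphic and moderate, and
$$F(\alpha;s,w)=F(\alpha^*;-s,w).$$
\end{lemma}

\begin{proof}
The functional equation, the convexity bound and Stirling's formula give $\Lambda(\chi;\alpha^s+it)\ll q^{3.7}e^{-2|t|-2|\im s|}$. Also $\theta_p(Y)=1+O(p^{-4})$ for $|Y|=1$. Hence the series converges absolutely and is moderate. The vector $(\alpha^*)^{-s}$ is a permutation of $\alpha^s$, and both $\theta_p$ and $M$ are invariant under $(\alpha,s)\mapsto(\alpha^*,-s)$.
\end{proof}

From now on we regard $s$ and $z$ as the independent variables, and write
$$X:=p^{-z},\qquad\lambda:=\tfrac12+\sigma-\eta\le\min_j(\re a_j,\re b_j).$$
Define $U_p(j)$ by the expansion, on $|Y|=1$,
$$\theta_p(Y)\prod_{i=1}^3(1-p^{-a_i}Y)^{-1}(1-p^{-b_i}Y^{-1})^{-1}=\sum_{j\in\mathbb Z}U_p(j)Y^j.$$
For $j\ge0$, let $d_p(j)$ and $d_p(-j)$ be the coefficients of $Y^j$ in $\prod_i(1-p^{-a_i}Y)^{-1}$ and in $\prod_i(1-p^{-b_i}Y)^{-1}$ respectively. Thus $|d_p(j)|\le(|j|+1)^2p^{-|j|\lambda}$. Finally put
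$$u_p(j):=\frac{U_p(j)}{1-X}\ \ (j\ne0),\qquad C_p:=\frac{U_p(0)-1}{1-X},\qquad\tau_p:=1-X+C_p(1-pX).$$

\begin{lemma}\label{l:local}
Suppose that $\eta/2\le\re z\le4$, $\frac{27}{100}\le\sigma\le3$ and $\re z+2\sigma\ge1$. Then $C_p\ll p^{-2\lambda}$, $\tau_p\ll1$, and for $j\neq0$,
\begin{equation}\label{e:local}
u_p(j)=d_p(j)+O\Big(j^2p^{-|j|\lambda}\big(p^{-9/10}+\mathbf 1_{|j|\ge2}\,p^{-\re z}\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Note that $\lambda>\frac34$, $|X|\le1$ and $(1-X)^{-1}\ll1$. The coefficients of the last three terms of $\theta_p$ are
$$\ll p^{-\re w-1/2+3\eta/2}\le p^{-1/2-\sigma-(\re z+2\sigma)+2\eta}\le p^{-\lambda-9/10}.$$
Therefore
$$\theta_p(Y)=1-\big(Xd_p(1)+O(p^{-\lambda-9/10})\big)Y-\big(Xd_p(-1)+O(p^{-\lambda-9/10})\big)Y^{-1}.$$
The coefficient of $Y^j$ in the product of the six Euler factors is $d_p(j)+O((|j|+1)^2p^{-(|j|+2)\lambda})$. Multiplying out, we get $U_p(0)=1+O(p^{-2\lambda})$, and for $j\ge1$,
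$$U_p(\pm j)=d_p(\pm j)-Xd_p(\pm1)d_p(\pm(j-1))+O(j^2p^{-j\lambda-9/10}).$$
For $j=1$ the main term is $(1-X)d_p(\pm1)$. The lemma follows.
\end{proof}

\begin{remark}
The purpose of $\theta_p$ is to remove the term $p^{-\re z}$ from \eqref{e:local} when $j=\pm1$. We are going to take $\re z=\eta$, and this term would then bring further $L$-functions into the proof of Lemma \ref{l:nonprin}.
\end{remark}

\subsubsection{Switching divisors}
Let
$$V(x):=\int_\R\Phi(t)G(\alpha^s+it)e^{-itx}dt.$$
By Lemma \ref{l:V}, $V(x)\ll e^{-2|\im s|-2|x|/3}$ in the range of Lemma \ref{l:local}.

In the sums below, $m$ and $n$ are coprime positive integers, $\kappa=\pm1$, and
$$x:=\log(m/n),\qquad N:=|m-\kappa n|.$$
For $(h,mn)=1$ put $\tau(h):=\prod_{p\mid h}\tau_p$ and
$$g(m,n,h):=\tau(h)\prod_{p\mid mn}u_p\big(\ord_p(m/n)\big)\prod_{p\nmid mnh}(1+C_p).$$
Lemma \ref{l:local} gives $g(m,n,h)\ll(mn)^{-\lambda+\epsilon}h^\epsilon$. Let $\D$ be the region $\frac{11}{10}<\sigma<3$, $\eta/2<\re z<4$.

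\begin{lemma}\label{l:switch}
The function $F$ continues to a moderate holomorphic function on $\D$, where
\begin{equation}\label{e:split}
F=M\pi^{-\delta-3s}\big(D+\zeta(z)^{-1}S-Z_1\big)
\end{equation}
with
\begin{align*}
D&:=\frac{V(0)}2\,\frac{\zeta(z-1)}{\zeta(z)^2}\prod_p\Big(1+C_p\frac{1-pX}{1-X}\Big),\\
S&:=\frac12\sum_{\substack{m,n,\kappa\\N\ne0}}V(x)N^{1-z}\sum_{h\mid N}g(m,n,h)h^{z-1},\\
Z_1&:=\sum_{m,n}V(x)\prod_pU_p\big(\ord_p(m/n)\big).
\end{align*}
\end{lemma}

\begin{proof}
Suppose first that $\re z>2$, so that everything converges absolutely. We have
$$\Lambda(\chi;\alpha^s+it)=\Big(\frac q\pi\Big)^{\delta+3s}G(\alpha^s+it)\prod_{j=1}^3L(a_j+it,\chi)L(b_j-it,\bar\chi).$$
The product of these six $L$-functions with $\prod_{p\nmid q}\theta_p(\chi(p)p^{-it})$ equals
$$\sum_{(mn,q)=1}\chi(m)\bar\chi(n)e^{-itx}\prod_{p\nmid q}U_p\big(\ord_p(m/n)\big).$$
We integrate over $t$, add the term $q=1$ (which is $Z_1$), and detect even characters by $\frac12\sum_\kappa\bar\chi(\kappa)$. The sum over $q$ and $\chi$ then factors, and
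\begin{multline}\label{e:factor}
\pi^{\delta+3s}Z(\alpha;s,w)+Z_1=\frac12\sum_{m,n,\kappa}V(x)\prod_{p\mid mn}U_p\big(\ord_p(m/n)\big)\\
\times\prod_{p\nmid mn}\Big(U_p(0)+\sum_{f\ge1}X^f\sums_{\chi\bmod p^f}\chi(m)\bar\chi(\kappa n)\Big).
\end{multline}
The only term with $N=0$ is $m=n=\kappa=1$. Since
\begin{equation}\label{e:phistar}
1+\sum_{f\ge1}\phi^*(p^f)X^f=\frac{(1-X)^2}{1-pX},
\end{equation}
this term equals $D$.

Now let $N\ne0$, $p\nmid mn$ and $k:=\ord_pN$. The character sum in \eqref{e:factor} is $\phi(p^f)\mathbf 1_{f\le k}-\phi(p^{f-1})\mathbf 1_{f-1\le k}$. So the factor at $p$ is $(1-X)c_k$, where
$$c_k:=C_p+\sum_{f=0}^k\phi(p^f)X^f.$$
We have $c_0=1+C_p$. For $k\geq1$, the relation $\phi(p^f)=p\phi(p^{f-1})$, valid for $f\ge2$, gives $c_k-pXc_{k-1}=\tau_p$. Hence
$$c_k=p^{k(1-z)}\Big(1+C_p+\tau_p\sum_{e=1}^kp^{e(z-1)}\Big).$$
This identity is the passage to the complementary divisor. At a prime $p\mid mn$ the factor is $(1-X)u_p(\ord_p(m/n))$. Multiplying over all primes, and noting that $h\mid N$ forces $(h,mn)=1$, we find that the terms with $N\ne0$ sum to $S/\zeta(z)$. This proves \eqref{e:split} for $\re z>2$.

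Throughout $\D$, the terms of $S$ are
$$\ll|V(x)|(m+n)^{1+\epsilon}(mn)^{-\lambda+\epsilon}\ll e^{-2|\im s|}(mn)^{1/2-\lambda+2\epsilon},$$
and $\lambda>1.59$. So $S$ converges absolutely and is moderate. The series $Z_1$ and the Euler product in $D$ converge absolutely as soon as $\lambda\ge1+\eta$. Finally, $M\zeta(z-1)/\zeta(z)^2$ and $M/\zeta(z)$ are entire and of polynomial growth in vertical strips.
\end{proof}

We will detect $h\mid N$ by characters modulo $h$, and treat the principal characters on a different line from the others. In the part of $\D$ where $\eta\le\re z\le\frac23$, define
$$P:=\frac12\sum_{m,n,\kappa}V(x)N^{1-z}\sum_{(h,mn)=1}\frac{g(m,n,h)h^{z-1}}{\phi(h)},$$
with $0^{1-z}=0$, and put
$$F_2:=M\pi^{-\delta-3s}\zeta(z)^{-1}P,\qquad F_1:=F-F_2.$$
The series $P$ converges absolutely for the same reason as $S$. Hence $F_1$ and $F_2$ are holomorphic and moderate there.

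To separate $m$ and $n$ we use the transform
$$R_\kappa(v,\omega):=\int_\R V(x)\,\big|e^{x/2}-\kappa e^{-x/2}\big|^{1-z}\big(2\cosh\tfrac x2\big)^{\omega}e^{vx}dx,$$
which is estimated in Lemma \ref{l:R}. By Fourier inversion,
\begin{equation}\label{e:inv}
V(x)N^{1-z}(m+n)^\omega=\frac{(mn)^{(1-z+\omega)/2}}{2\pi}\int_\R R_\kappa(it,\omega)\Big(\frac mn\Big)^{-it}dt.
\end{equation}

\subsubsection{The non-principal characters}

\begin{lemma}\label{l:nonprin}
For $\re z=\eta$, the function $F_1$ continues holomorphically in $s$ to $\frac12+2\eta<\sigma<3$, and is moderate there.
\end{lemma}

\begin{proof}
In this range Lemma \ref{l:local} applies and $\lambda>1+\eta$. So the terms $D$ and $Z_1$ of \eqref{e:split} are acceptable, and it remains to treat $S-P$. We start in $\D$.

Fix a smooth function $\vartheta$ on $[0,\infty)$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. If $N\ne0$ and $(h,mn)=1$, then since $N\le m+n$,
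$$\mathbf 1_{h\mid N}=\vartheta\Big(\frac h{m+n}\Big)\frac1{\phi(h)}\sum_{\psi\bmod h}\psi(m)\bar\psi(\kappa n).$$
We insert this in $S$. The term $N=0$ may now be included, because $0^{1-z}=0$. We obtain $S-P=E-T$, where $E$ is the contribution of the non-principal $\psi$, and $T$ is the series $P$ with the extra factor $1-\vartheta(h/(m+n))$.

In $T$ we have $h>m+n$, so the sum over $h$ is $\ll(mn)^{-\lambda+\epsilon}(m+n)^{\eta-1+\epsilon}$. This compensates for $N^{1-z}$. Thus $T$ converges absolutely, and is moderate, for $\lambda>1+\eta$.

In $E$ we write
$$\vartheta\Big(\frac h{m+n}\Big)=\frac1{2\pi i}\int_{\re\xi=\eta}\widetilde\vartheta(z+\xi)\Big(\frac{m+n}h\Big)^{z+\xi}d\xi$$
and apply \eqref{e:inv} with $\omega=z+\xi$. This gives
\begin{equation}\label{e:E}
E=\frac1{8\pi^2i}\sum_\kappa\int_{\re\xi=\eta}\widetilde\vartheta(z+\xi)\sum_{h}\frac{\tau(h)}{h^{1+\xi}\phi(h)}\sum_{\substack{\psi\bmod h\\\psi\ne\psi_0}}\psi(\kappa)\int_\R R_\kappa(it,z+\xi)\mathcal L(\psi,t)\,dt\,d\xi,
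\end{equation}
where
$$\mathcal L(\psi,t):=\prod_{p\nmid h}\Big(1+C_p+\sum_{j\ne0}u_p(j)p^{|j|(1+\xi)/2}\big(\psi(p)p^{-it}\big)^j\Big).$$
All of this converges absolutely in $\D$, where $\lambda-\frac12(1+\eta)>1$.

Put $a_j':=a_j-\frac12(1+\xi)$ and $b_j':=b_j-\frac12(1+\xi)$. For $\sigma>\frac12+2\eta$ their real parts exceed $\frac12+\frac\eta2$. By \eqref{e:local}, the factor of $\mathcal L$ at $p$ is then
$$1+\sum_{j=1}^3\big(\psi(p)p^{-a_j'-it}+\bar\psi(p)p^{-b_j'+it}\big)+O(p^{-1-\eta}).$$
Therefore $\mathcal L(\psi,t)$ is $\prod_jL(a_j'+it,\psi)L(b_j'-it,\bar\psi)$ times an absolutely convergent Euler product, which is bounded uniformly in $h,\psi,t$ and $\xi$. As $\psi$ is non-principal, this continues $\mathcal L$ holomorphically to $\sigma>\frac12+2\eta$.

We bound the product of the six $L$-functions by the sum of their sixth powers, and translate $t$ in each term. The translation costs a power of $1+|s|+|\xi|$. By Lemmas \ref{l:R} and \ref{l:mean}, the block $h\asymp H$, $1+|t|\asymp T_1$ in \eqref{e:E} contributes
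$$\ll e^{-2|\im s|}(1+|s|+|z|+|\xi|)^C\,H^{-2-\eta+\epsilon}\,T_1^{-2+\eta}\cdot H^{2+\epsilon}T_1^{7/4+\epsilon}.$$
With $\epsilon=\eta/4$ this is summable over dyadic $H$ and $T_1$. Since $\widetilde\vartheta(z+\xi)$ decays faster than any power of $|z+\xi|$, the expression \eqref{e:E} is holomorphic and moderate in the stated range.
\end{proof}

\subsubsection{The principal characters}

\begin{lemma}\label{l:prin}
For $\re z=\frac23$, the function $F_2$ continues holomorphically in $s$ to $\frac{27}{100}<\sigma<3$, and is moderate there.
\end{lemma}

\begin{proof}
Lemma \ref{l:local} applies in this range. We now put
$$a_j':=a_j-\tfrac12(1-z),\qquad b_j':=b_j-\tfrac12(1-z),\qquad\sigma':=\sigma+\tfrac13.$$
The real parts of $a_j'$ and $b_j'$ lie within $\eta$ of $\sigma'$, and exceed $\frac35$. The sum over $h$ in $P$ is an Euler product, whose factor at $p\nmid mn$ is
$$u_p(0):=1+C_p+\tau_p\sum_{e\ge1}\frac{p^{e(z-1)}}{\phi(p^e)}=1+O(p^{-4/3}).$$
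Let $R(v):=\frac12\sum_\kappa R_\kappa(v,0)$. By \eqref{e:inv}, we have in $\D$
$$P=\frac1{2\pi i}\int_{\re v=0}R(v)\prod_p\Big(\sum_{j\in\mathbb Z}u_p(j)p^{|j|(1-z)/2-jv}\Big)dv.$$

Suppose that $|\re v|\le\frac25$, so that $a_j'+v$ and $b_j'-v$ have real parts at least $\frac15$. Let $\zeta_p^+$ and $\zeta_p^-$ be the Euler factors of $\prod_j\zeta(a_j'+v)$ and $\prod_j\zeta(b_j'-v)$. By \eqref{e:local}, the factor at $p$ above is
$$\zeta_p^++\zeta_p^--1+O\big(p^{-4/3}+p^{-1/5-9/10}+p^{-2/5-2/3}\big).$$
Moreover
$$\frac{\zeta_p^++\zeta_p^--1}{\zeta_p^+\zeta_p^-}=1-\Big(1-\frac1{\zeta_p^+}\Big)\Big(1-\frac1{\zeta_p^-}\Big)=1+O(p^{-6/5}).$$
Hence the integrand equals
$$f(v):=R(v)A(v)\prod_{j=1}^3\zeta(a_j'+v)\zeta(b_j'-v),$$
where $A(v)=\prod_p(1+O(p^{-16/15}))$ is holomorphic and bounded for $\sigma>\frac{27}{100}$ and $|\re v|\le\frac25$.

Write $J_c:=\frac1{2\pi i}\int_{\re v=c}f(v)\,dv$. By Lemma \ref{l:R}, $R(v)$ decays like $|v|^{-4/3}$. Since $\frac{19}{15}<\frac43$, Lemma \ref{l:mean} shows that $J_c$ is moderate whenever the six arguments of $\zeta$ have real parts at least $\frac35$ and at distance at least $\frac1{25}$ from $1$. The pointwise bound for $\zeta$ in the proof of that lemma allows us to move the line. Thus $P$ is continued successively by
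$$P=\begin{cases}
J_0&\text{if }\sigma'>1+\eta,\\[2pt]
J_{1/5}-\sum_j\operatorname{Res}_{v=b_j'-1}f&\text{if }\frac9{10}<\sigma'<\frac{11}{10},\\[2pt]
J_0+\sum_j\operatorname{Res}_{v=1-a_j'}f-\sum_j\operatorname{Res}_{v=b_j'-1}f&\text{if }\sigma'<1-\eta.
\end{cases}$$
For the estimates we use these formulas on $\sigma'\ge\frac{21}{20}$, on $\frac{19}{20}\le\sigma'\le\frac{21}{20}$ and on $\sigma'\le\frac{19}{20}$ respectively. The integrals are then moderate.

The residues are taken at points with $|\re v|<\frac25$. Since $\alpha$ is admissible,
$$\operatorname{Res}_{v=1-a_j'}f=R(1-a_j')A(1-a_j')\prod_{i\ne j}\zeta(1+\alpha_i-\alpha_j)\prod_{i=1}^3\zeta(a_j'+b_i'-1),$$
and the first product is bounded. The other three residues have the same shape. Their only singularities are the poles of $\zeta$ at $a_j'+b_i'=2$, that is at $a_j+b_i+z=3$. These are cancelled by $M$, and what remains is moderate.
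\end{proof}

\subsubsection{Proof of Proposition \ref{p:cont}}

\begin{proof}
Suppose first that $6<\re w<7$ and $|\re s_0|<\frac65$. Cauchy's formula on the strip $|\sigma|\le\frac65$, together with Lemma \ref{l:sym}, gives
\begin{equation}\label{e:cauchy}
F(\alpha;s_0,w)=K(\alpha;s_0,w)+K(\alpha^*;-s_0,w),\qquad K(\alpha;s_0,w):=\frac1{2\pi i}\int_{\sigma=6/5}\frac{F(\alpha;s,w)}{s-s_0}\,ds.
\end{equation}
Keeping $w$ fixed, we move the line to the right until $\re z=\frac23$. There we write $F=F_1+F_2$, and we move the integral of $F_1$ further, until $\re z=\eta$. These shifts take place inside $\D$ and cross no pole. Taking $z$ as the variable of integration, with $s=\frac13(w-\delta-z)$, we obtain
\begin{equation}\label{e:K}
K(\alpha;s_0,w)=\frac1{6\pi}\int_{\re z=\eta}\frac{F_1}{s-s_0}\,|dz|+\frac1{6\pi}\int_{\re z=2/3}\frac{F_2}{s-s_0}\,|dz|.
\end{equation}

Let $\U$ be the region
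$$\tfrac32+8\eta<\re w<7,\qquad|\re s_0|<\tfrac13(\re w-1).$$
For $(s_0,w)\in\U$ we have $\frac12+2\eta<\sigma<3$ in the first integral of \eqref{e:K}, and $\frac{27}{100}<\sigma<3$ in the second. In both, $|s-s_0|>\frac1{10}$. By Lemmas \ref{l:nonprin} and \ref{l:prin}, the right-hand side of \eqref{e:K} is holomorphic on $\U$ and is $O((1+|w|)^C)$. The vector $\alpha^*$ is also admissible, so \eqref{e:cauchy} continues $F$ to $\U$ with the same bound.

At $s=0$, the number $a_i+b_j+z-3$ equals $w-2-\delta(\alpha')$, where $\alpha'$ is $\alpha$ with $\alpha_i$ and $\alpha_{j+3}$ exchanged. Therefore
$$M|_{s=0}=\big((w-\delta-1)\zeta(w-\delta)(w+\delta-1)\zeta(w+\delta)\big)^2\prod_I\big(w-2-\delta(\alpha_I)\big).$$
For $\re w>\frac32$ this has twenty simple zeros, and its reciprocal is bounded when $|w-2|\ge\frac1{10}$. Dividing $F(\alpha;0,w)$ by it proves the proposition, except for the values of the residues.

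The regions $\U$ and $\D$ are convex, and our two continuations of $F$ agree when $\frac{11}{10}<\sigma<\frac65$ and $6<\re w<7$. So they agree on $\U\cap\D$. Consider the points with $z=2$ and $-\frac1{10}<\sigma<\frac32$, all of which lie in $\U$. If $\sigma>\frac{11}{10}$, then only $D$ survives in \eqref{e:split}, and \eqref{e:phistar} gives
\begin{equation}\label{e:rho}
F=\frac M{z-2}\,\rho(s),\qquad\rho(s):=\frac{V(0)}{2\pi^{\delta+3s}}\prod_p\Big(1-\frac1p\Big)\Big(U_p(0)+\sum_{f\ge1}\frac{\phi^*(p^f)}{p^{2f}}\Big).
\end{equation}
For $z=2$ and $\sigma>-\frac1{10}$ we have $\theta_p(Y)=1+O(p^{-19/10})$ on $|Y|=1$, and hence
$$U_p(0)=1+\sum_{i,j=1}^3p^{-a_i-b_j}+O(p^{-3/2}).$$
The product in \eqref{e:rho} is thus $\prod_{i,j}\zeta(a_i+b_j)$ times an absolutely convergent product. This continues $\rho$ meromorphically to $\sigma>-\frac1{10}$, and \eqref{e:rho} persists there. At $s=0$ we have $\theta_p=1$ and $U_p(0)=\B_p(\alpha)$, so $\rho(0)=r(\alpha)$. Since $M/(z-2)$ does not vanish at $s=0$, $z=2$, the residue of $Z(\alpha;w)$ at $w=2+\delta(\alpha)$ is $r(\alpha)$.

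Finally, each $\alpha_I$ is admissible and $Z(\alpha_I;w)=Z(\alpha;w)$. Applying what we have just proved to $\alpha_I$ gives the other nineteen residues.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}
Take $\eta:=\min(\epsilon/9,10^{-3})$, and suppose first that $\alpha$ is admissible. Let $\mathcal M(\alpha)$ denote the left-hand side of \eqref{e:main}. By Mellin inversion,
$$\mathcal M(\alpha)=\frac1{2\pi i}\int_{\re w=13/2}Z(\alpha;w)\widetilde\Psi(w)Q^wdw.$$
We move the line to $\re w=\frac32+9\eta$. Proposition \ref{p:cont} and the rapid decay of $\widetilde\Psi$ give
\begin{equation}\label{e:S}
\mathcal M(\alpha)=Q^2\mathcal S(\alpha)+O(Q^{3/2+\epsilon}),\qquad\mathcal S(\alpha):=\sum_Ir(\alpha_I)\widetilde\Psi\big(2+\delta(\alpha_I)\big)Q^{\delta(\alpha_I)}.
\end{equation}

We next evaluate the main term of \eqref{e:main}. Replacing $\phi^\flat(q)$ by $\frac12\phi^*(q)$ costs $O(Q^{3/2})$. By \eqref{e:phistar},
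\begin{align*}
\sum_{q\geq1}\frac{\phi^*(q)}{q^z}\prod_{p\nmid q}\frac{\B_p}{\Z_p}\prod_{p\mid q}\frac1{\Z_p}
&=\prod_p\frac1{\Z_p}\Big(\B_p+\sum_{f\ge1}\phi^*(p^f)X^f\Big)\\
&=\zeta(z-1)\prod_p\frac{\B_p-pX(\B_p-1)-2X+X^2}{\Z_p}.
\end{align*}
The last product converges absolutely for $\re z\ge\frac54$. Another Mellin inversion therefore yields
$$\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\int_\R\Phi(t)\Q(q;\alpha+it)\,dt=r(\alpha)\widetilde\Psi\big(2+\delta(\alpha)\big)Q^{2+\delta(\alpha)}+O(Q^{3/2}).$$
Summing this over the twenty vectors $\alpha_I$ and comparing with \eqref{e:S}, we obtain \eqref{e:main} for admissible $\alpha$.

By Remark \ref{r:holo}, the function $\mathcal S(\alpha)$ and the main term of \eqref{e:main} are holomorphic for $|\alpha_j|<\eta$, and so is $\mathcal M(\alpha)$. We have bounded the errors in \eqref{e:main} and \eqref{e:S} on the torus $|\alpha_j|=3^{j-7}\eta$. By the maximum principle in each variable, the same bounds hold for $|\alpha_j|\le\eta_0:=3^{-6}\eta$.
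\end{proof}

\section{Further Proofs}

We now deduce the statements of Section \ref{s:ex} from \eqref{e:S}, which we have shown to hold for $|\alpha_j|\le\eta_0$. Expanding $Q^{\delta(\alpha_I)}$, we write $\mathcal S(\alpha)=\sum_{n\ge0}\mathcal S_n(\alpha)(\log Q)^n$, where
$$\mathcal S_n(\alpha):=\frac1{n!}\sum_Ir(\alpha_I)\widetilde\Psi\big(2+\delta(\alpha_I)\big)\delta(\alpha_I)^n.$$
Each $\mathcal S_n$ is holomorphic by Remark \ref{r:holo}. Along a generic line through the origin, $r(\alpha_I)$ has a pole of order at most $9$, so $\mathcal S_n$ vanishes at the origin to order at least $n-9$. Consequently, a derivative of $\mathcal S$ of total order $k$ at $\alpha=0$ is a polynomial in $\log Q$ of degree at most $9+k$.

\begin{proof}[Proof of Theorem \ref{t:ex1}]
Take $\Phi=1$ and $\alpha=0$ in \eqref{e:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex2}]
Take $\alpha=0$ and
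$$\Phi(t):=e^{-(t-t_0)^2}\,\Gamma\Big(\frac14+\frac{it}2\Big)^{-3}\Gamma\Big(\frac14-\frac{it}2\Big)^{-3}.$$
This function is entire, and it satisfies Hypothesis \ref{h:phi} by Stirling's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex3}]
For $\alpha_j=i\nu_j$ we have $\Lambda(\chi;\alpha+it)=\prod_j\Xi_\chi(t+\nu_j)$. Take $\Phi=1$ and differentiate \eqref{e:S} at $\alpha=0$. Since $\eta_0$ does not depend on $Q$, Cauchy's inequalities show that the derivatives of the error are still $O(Q^{3/2+\epsilon})$.
\end{proof}

\appendix
\section{Generalities on Fourier integrals and mean values}

\begin{lemma}\label{l:V}
For $\frac{27}{100}\le\sigma\le3$ and $k=0,1,2$, we have $V^{(k)}(x)\ll e^{-2|\im s|-2|x|/3}$.
\end{lemma}

\begin{proof}
We have $G(\alpha^s+it)=\prod_j\Gamma(\frac12(a_j+it))\Gamma(\frac12(b_j-it))$, with $\re a_j,\re b_j>\frac34$. In the strip $|\im t|\le\frac23$ this has no poles, and it is $O(e^{-2|\re t|-2|\im s|})$ by Stirling's formula. Differentiate under the integral, and move the line to $\im t=-\frac23\operatorname{sgn}x$.
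\end{proof}

\begin{lemma}\label{l:R}
Suppose that $\frac{27}{100}\le\sigma\le3$, $\eta\le\re z\le\frac23$, $\re\omega\ge0$ and $|\re v|+\frac12\re(1-z+\omega)\le\frac35$. Then $R_\kappa(v,\omega)$ is holomorphic, and
$$R_\kappa(v,\omega)\ll e^{-2|\im s|}(1+|z|+|\omega|)^4(1+|v|)^{\re z-2}.$$
\end{lemma}

\begin{proof}
Let $t:=\im v$ and $B:=e^{-2|\im s|}(1+|z|+|\omega|)^2$. By Lemma \ref{l:V}, the integrand is $f(x)|x|^{1-z}e^{itx}$ if $\kappa=1$, and $f(x)e^{itx}$ if $\kappa=-1$, where $f$ is smooth and $f,f',f''\ll Be^{-|x|/20}$. This gives holomorphy, and the bound for $|t|\le1$.

Let $|t|>1$. For $\kappa=-1$ we integrate by parts twice. For $\kappa=1$ we integrate by parts once, after which the range $|x|\le1/|t|$ contributes
$$\ll\frac{B(1+|z|)}{|t|}\int_0^{1/|t|}x^{-\re z}dx\ll B(1+|z|)|t|^{\re z-2}.$$
On $|x|>1/|t|$ we integrate by parts again. The boundary terms and the remaining integral are $\ll B(1+|z|)^2|t|^{\re z-2}$.
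\end{proof}

\begin{lemma}\label{l:mean}
Let $H,T\ge3$. For $\frac12+\frac\eta2\le\beta\le4$,
$$\sum_{h\le H}\sum_{\substack{\psi\bmod h\\\psi\ne\psi_0}}\int_{-T}^T|L(\beta+it,\psi)|^6dt\ll H^{2+\epsilon}T^{7/4+\epsilon}.$$
For $\frac35\le\beta\le4$ with $|\beta-1|\ge\frac1{25}$,
$$\int_{-T}^T|\zeta(\beta+it)|^6dt\ll T^{19/15+\epsilon}.$$
\end{lemma}

\begin{proof}
Proposition 3.2 of \cite{CLMR8}, a hybrid form of Huxley's large sieve bound, states that
$$\sum_{h\le H}\sum_{\psi\bmod h}\int_0^T|L(\tfrac12+it,\psi)|^8dt\ll H^2T^2(\log HT)^{16}.$$
Negative $t$ are covered by conjugation, and H\"older's inequality gives the first estimate with $\frac12$ in place of $\beta$. For non-principal $\psi$, we integrate $L(u,\psi)^6e^{(u-\beta-it)^2}/(u-\beta-it)$ around the strip $\frac12\le\re u\le5$, and get
$$|L(\beta+it,\psi)|^6\ll1+\int_\R|L(\tfrac12+it+iy,\psi)|^6e^{-y^2}dy.$$
The first estimate follows.

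In the second range, Weyl's bound and convexity give $\zeta(\beta+it)\ll(1+|t|)^{2/15+\epsilon}$, and the fourth moment of $\zeta(\beta+it)$ on $[-T,T]$ is $O(T^{1+\epsilon})$ (see Chapters V and VII of \cite{Tit}). These two facts imply the second estimate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} S. Baluyot and M. \v Cech, \emph{Multiple Dirichlet series predictions for moments of $L$-functions: unitary, symplectic and orthogonal examples}, arXiv:2501.12529.

\bibitem{CLMR8} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{The eighth moment of Dirichlet $L$-functions II}, arXiv:2307.13194.

\bibitem{CLMR6} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{The sixth moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. (3) \textbf{91} (2005), 33--104.

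\bibitem{ALS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. \textbf{22} (2012), 1257--1288.

\bibitem{CKLT} J. B. Conrey, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, \emph{Critical zeros and unconditional mean value theorems for twisted $\mathrm{PGL}(2)$ and $\mathrm{PGL}(3)$ $L$-functions}, arXiv:2607.00282.

\bibitem{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. \textbf{139} (2003), 297--360.

\bibitem{DW} A. Diaconu and I. Whitehead, \emph{On the third moment of $L(\frac12,\chi_d)$ II: the number field case}, arXiv:1804.00690.

\bibitem{Hoo} C. Hooley, \emph{On the Barban--Davenport--Halberstam theorem I}, J. Reine Angew. Math. \textbf{274/275} (1975), 206--223.

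\bibitem{Hux} M. N. Huxley, \emph{The large sieve inequality for algebraic number fields II}, Proc. London Math. Soc. (3) \textbf{21} (1970), 108--128.

\bibitem{Tit} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, second edition, Oxford University Press, 1986.

\bibitem{You} M. P. Young, \emph{The third moment of quadratic Dirichlet $L$-functions}, Selecta Math. (N.S.) \textbf{19} (2013), 509--543.

\end{thebibliography}

\end{document}
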